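\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\puniq}{p_{\rm uniq}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up below the exponent 11/5]{Finite time blow-up for heterogeneous fluids below the critical power-law exponent $11/5$}
\author{Claude}
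\date{Autonomous unpublished manuscript}

\keywords{non-Newtonian fluids, Navier--Stokes equations, variable viscosity, blow-up}
\subjclass[2020]{76A05, 76D03, 35B44}

\begin{abstract}
We consider unforced three-dimensional incompressible flows with no-slip walls and viscous stress $\nu(x)(\delta+|Du|)^{p-2}Du$. The scalar coefficient $\nu$ is independent of time and lies between two positive constants. For $p\ge11/5$ and $\delta>0$, regular data give a unique solution, which stays regular. We prove that regularity fails for every $p\in[2,11/5)$. There is a coefficient $\nu$, smooth outside a single point, and an open set of initial data, for which every Leray--Hopf solution concentrates at that point in finite time, at least at the self-similar rate. Hence $11/5$ is the exact threshold for global regularity in this class of fluids. The case $p=2$ gives blow-up from smooth data for the unforced Navier--Stokes equations with a variable viscosity.
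\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the system
\begin{equation}\label{eq}
\partial_tu+(u\cdot\nabla)u-\diver\big(\nu(x)S_\delta(Du)\big)+\nabla\pi=0,\qquad \diver u=0
\end{equation}
in $(0,T)\times\Omega$, where $\Omega\subset\rr^3$ is a bounded domain, together with
\[
u=0\quad\text{on }(0,T)\times\partial\Omega,\qquad u(0)=u_0 .
\]
Here $u$ is the velocity, $Du$ its symmetric gradient and $\pi$ the pressure. The stress follows the power law, with a measurable coefficient $\nu$:
\begin{equation}\label{law}
S_\delta(A)=(\delta+|A|)^{p-2}A,\qquad p\ge2,\quad\delta\ge0,\qquad 0<\inf\nu\le\sup\nu<\infty .
\end{equation}

Bul\'\i\v cek, Kaplick\'y and Pra\v z\'ak \cite{BKP} showed that for $p\ge11/5$ a datum in $W^{1,p}$ produces a solution with enough regularity to be unique. They work only with differences in time, so a coefficient $\nu(x)$ does not affect their argument. Below $11/5$ the energy no longer controls the convective term. The question is whether solutions can then really break down, or whether only the estimates do.

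We show that they do break down. For each $p\in[2,11/5)$ we construct $\nu$ and an open set of data such that all Leray--Hopf solutions satisfy
\[
\|u(t)\|_\infty\ge c\,(T^*-t)^{-\frac{p-1}2},\qquad
\|\nabla u(t)\|_p\ge c\,(T^*-t)^{-\frac{5p-9}{2p}}
\]
up to some finite time $T^*$. There is no external force, the convective term is the true one, and the stress is local and isotropic. The singularity is caused by convection: without that term the norm $\|\nabla u\|_p$ stays bounded for every $\nu$.

The proof has three parts. First, a suitable arrangement of highly viscous inclusions forces the velocity to lie close to any prescribed finite-dimensional space, while the fields of that space see almost only the viscosity $1$. Repeating the arrangement on a geometric sequence of annuli reduces \eqref{eq}, approximately, to a system of ordinary differential equations which we are free to design. Second, we design a system with a stable cascade of energy to small scales. Third, we show that the error of the reduction does not accumulate over infinitely many scales.

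Our coefficient has a large contrast, which we do not estimate, and it is discontinuous at the singular point. We make no claim about constant $\nu$.

Section~\ref{s:bib} discusses related work and Section~\ref{s:pre} states the results. The inclusions and the modes are constructed in Section~\ref{s:aux}. The cascade and the proof of the main theorem are in Section~\ref{s:prf}.

\section{Bibliographical overview}\label{s:bib}

The model and the exponent $11/5$ go back to Ladyzhenskaya \cite{La}. For periodic flows, global strong solutions for $p\ge11/5$ are treated in \cite{MNRR}. For no-slip walls, spatial regularity is studied in \cite{BKR}. Regularity in time and uniqueness were obtained in \cite{BEKP} for $p>11/5$ and in \cite{BKP} for $p\ge11/5$. Below this value weak solutions still exist \cite{Wo}. Burczak, Modena and Sz\'ekelyhidi \cite{BMS} showed that distributional solutions are then not unique. Their solutions are rough, and do not describe the breakdown of a regular flow.

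For the Navier--Stokes equations with constant viscosity, singularities driven by non-smooth forces are studied in \cite{GG}. Blow-up with a smooth force was obtained in 2026 by OpenAI; see the simplified proof by Lei and Ren \cite{LR}. These results concern $p=2$ and rely on the force. We do not use them, and we know of no earlier example of convective blow-up from smooth data for an unforced system of the form \eqref{eq}--\eqref{law}.

The closest work is that of Tao \cite{Ta}, who proved blow-up after replacing the convective term by a nonlocal averaged version. We keep that term and alter only the coefficient of viscosity. From \cite{Ta} we take the strategy of embedding a designed system of ordinary differential equations. We also take the idea of producing a delayed and abrupt transfer of energy by amplifying an exponentially small seed. Our quadratic interactions are those of the Obukhov and Katz--Pavlovi\'c models, see \cite{KZ}. In our system the stages are also coupled by friction, which is what makes the cascade stable.

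The idea that stiff frameworks can impose essentially arbitrary linear constraints comes from the theory of elastic composites. It is due to Milton and Cherkaev \cite{MC} and to Camar-Eddine and Seppecher \cite{CS}. We need a version for solenoidal fields, for $p\ge2$, and with a fixed lower bound on the coefficient. We prove it directly in Lemma~\ref{l:incl}.

\section{Preliminaries}\label{s:pre}

\subsection{Function spaces}
Let $G$ and $V_p$ be the closures of the solenoidal fields from $C_c^\infty(\Omega)$ in $L^2$ and in $W^{1,p}$. Their elements are extended by zero. The ball of radius $\rho$ about the origin is $B_\rho$. The space of rigid motions $x\mapsto v+\omega\times x$ is $\cR$, and
\[
b(u,v,w)=\int(u\cdot\nabla v)\cdot w\,dx .
\]
For $2\le p<11/5$ put $p^*=3p/(3-p)$ and $1/r=1-1/p-1/p^*$. Both $r$ and $2p'$ lie in $[2,p^*]$. Hence, by the inequalities of Korn and Sobolev on $\rr^3$,
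\begin{equation}\label{sob}
\|w\|_{p^*}+\|\nabla w\|_p\le C\|Dw\|_p,\qquad
\|w\|_r+\|w\|_{2p'}\le C(\|w\|_2+\|\nabla w\|_p)
\end{equation}
for $w\in V_p$, with $C$ independent of $\Omega$.

The potential of $S_\delta$ is $W_\delta(A)=\int_0^{|A|}(\delta+s)^{p-2}s\,ds$. With constants depending only on $p$,
\begin{equation}\label{W}
\begin{gathered}
|A|^p/p\le W_\delta(A)\le C(\delta^p+|A|^p),\qquad W_\delta(A+B)\le C\big(W_\delta(A)+W_\delta(B)\big),\\
\big(S_\delta(A)-S_\delta(B)\big):(A-B)\ge cW_\delta(A-B),\\
|S_\delta(A+B)-S_\delta(A)-S_\delta(B)|\le C(\delta+|A|+|B|)^{p-2}\min\{|A|,|B|\}.
\end{gathered}
\end{equation}
We write $\cW(h;E)=\int_E\nu W_\delta(Dh)\,dx$ and $\cW(h)=\cW(h;\rr^3)$.

\subsection{Weak formulation and classical results}
It is convenient to allow a constant $\gamma>0$ in front of the convective term. The system \eqref{eq} is the case $\gamma=1$.

\begin{definition}
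A \emph{weak solution} is a function $u\in L^p(0,T;V_p)$, weakly continuous on $[0,T]$ with values in $G$, such that $u(0)=u_0$ and
\[
\frac d{dt}(u,\phi)+\gamma b(u,u,\phi)+\int\nu S_\delta(Du):D\phi\,dx=0\qquad\text{for all }\phi\in V_p
\]
in the sense of distributions. It is a \emph{Leray--Hopf solution} if
\begin{equation}\label{ei}
\tfrac12\|u(t)\|_2^2+\int_s^t\!\!\int\nu S_\delta(Du):Du\le\tfrac12\|u(s)\|_2^2\qquad\text{for all }t\in[s,T]
\end{equation}
holds for $s=0$ and for almost every $s>0$.
\end{definition}

Such solutions exist for every $u_0\in G$, by the construction of \cite{Wo}. As usual, \eqref{ei} follows from the energy identity of the approximations and their strong convergence in $L^2$.

Let $v\in L^\infty(0,T;V_p)\cap W^{1,2}(0,T;G)$. After mollification in time, $v$ is an admissible test function. Combining the resulting identity with \eqref{ei}, we get for $w=u-v$ the relative energy inequality
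\begin{equation}\label{rel}
\begin{split}
\tfrac12\|w(t)\|_2^2+c\int_0^t\cW(w)\le{}&\tfrac12\|w(0)\|_2^2-\gamma\int_0^tb(w,v,w)\\
&-\int_0^t\Big[(\partial_tv,w)+\gamma b(v,v,w)+\int\nu S_\delta(Dv):Dw\Big].
\end{split}
\end{equation}

We also use the gradient flow of $\cW$ in $G$, see \cite[Chapter III]{Br}. For $h^0\in V_p$ there is $h\in W^{1,2}(0,T;G)$ with $h(0)=h^0$ and
\begin{equation}\label{flow}
(\partial_th,\phi)+\int\nu S_\delta(Dh):D\phi=0\quad(\phi\in V_p),\qquad
\int_0^t\|\partial_th\|_2^2+\cW(h(t))\le\cW(h^0).
\end{equation}

Finally, let $\puniq=2p/(2p-3)$. The main theorem of \cite{BKP}, for zero force, reads as follows: \emph{if $p\ge11/5$, $\delta=1$ and $u_0\in V_p$, then the weak solution belongs to $L^{\puniq}(0,T;V_p)$ and is unique.} It is stated there for stresses independent of $x$. Its proof uses the stress only through pointwise monotonicity and growth inequalities and involves no translation or differentiation in space, so it applies without change under \eqref{law}.

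\subsection{Main result}

\begin{theorem}\label{t:main}
Let $2\le p<11/5$. There are $\lambda>1$ and a bounded function $\nu\in C^\infty(\rr^3\setminus\{0\})$, with $\nu\ge1$ and $\nu(\lambda x)=\nu(x)$, which have the following property.

Let $\Omega$ be a bounded domain containing the origin, and let $\delta\ge0$ and $T>0$. Then there are a nonempty open set $\mathcal U\subset V_p$ and constants $c,C>0$ such that every Leray--Hopf solution of \eqref{eq} with $u_0\in\mathcal U$ has a time $T^*\in(0,T)$ for which
\begin{equation}\label{conc}
\int_{|x|<C(T^*-t)^{(3-p)/2}}|u(t,x)|^2\,dx\ge c\,(T^*-t)^{\frac{11-5p}2}\qquad\text{for all }t\in[0,T^*).
\end{equation}
In particular,
\begin{equation}\label{rates}
\|u(t)\|_\infty\ge c\,(T^*-t)^{-\frac{p-1}2},\qquad\|\nabla u(t)\|_p\ge c\,(T^*-t)^{-\frac{5p-9}{2p}}.
\end{equation}
The set $\mathcal U$ contains fields from $C_c^\infty(\Omega\setminus\{0\})$, and it can be chosen inside any ball of $G$ about zero. The same holds with a coefficient $\nu$ that takes only two values instead of being smooth.
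\end{theorem}

\begin{corollary}\label{c:thr}
Let $p\ge2$, $\delta=1$, and let $\Omega$ be a bounded Lipschitz domain. The system \eqref{eq} has a weak solution in $L^{\puniq}(0,T;V_p)$ for all $\nu$ as in \eqref{law} and all solenoidal $u_0\in C_c^\infty(\Omega)$ if and only if $p\ge11/5$.
\end{corollary}

\begin{corollary}\label{c:ns}
There is a viscosity $\nu$, between two positive constants and smooth outside the origin, such that in every bounded domain containing the origin the unforced Navier--Stokes equations
\[
\partial_tu+(u\cdot\nabla)u-\diver(\nu Du)+\nabla\pi=0,\qquad\diver u=0,
\]
have a smooth compactly supported datum for which no Leray--Hopf solution belongs to any of the classes $L^s(0,T;L^q)$ with $2/s+3/q\le1$ and $q>3$.
\end{corollary}

\section{Auxiliary constructions}\label{s:aux}

From now on $2\le p<11/5$.

\subsection{Stiff inclusions}
The first lemma constructs a thin rod with hinges. It transmits one linear condition between the rigid motions of its two ends, and it can follow given fields at negligible cost. Write $\cT_\ell=(-\ell,\ell)^2\times(0,L)$.

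\begin{lemma}\label{l:rod}
Let $0<l_0<l_1<L$. Let $\phi_1,\dots,\phi_N$ be smooth and solenoidal near the segment $[0,L]e_3$. Suppose that $\phi_i=R_i^0\in\cR$ near $[0,l_0]e_3$ and $\phi_i=R_i^1\in\cR$ near $[l_1,L]e_3$. Let $F$ be a linear functional on $\cR$ with
\[
F(e_3\times x)\ne0,\qquad F(R_i^0)=F(R_i^1)\quad(i=1,\dots,N).
\]
For a sequence $\ell\to0$ there are open convex polyhedra $\Sigma_0,\dots,\Sigma_n\subset\cT_\ell$, with $\Sigma_0$ and $\Sigma_n$ adjacent to the two ends, and Lipschitz solenoidal fields $\tilde\phi_i$, such that:
\begin{enumerate}
\item $\tilde\phi_i=\phi_i$ outside $\cT_{2\ell}\cap\{l_0<x_3<l_1\}$, $|\nabla\tilde\phi_i|\le C$ with $C$ independent of $\ell$, and $D\tilde\phi_i=0$ on each $\Sigma_m$;
\item if $u\in W^{1,2}(\cT_\ell)$ equals $R_m\in\cR$ on $\Sigma_m$ for each $m$, then $F(R_0)=F(R_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $T_0=e_3\times x$. Let $Q$ be a point within distance $\ell$ of the segment and let $\{h,h'\}=\{1,2\}$. For small $\ell$ there is a unique $\sigma$, with $|\sigma|\le C$, such that $F$ annihilates the rotation
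\[
T=d\times(x-Q),\qquad d=e_h+\sigma e_3 .
\]
Set $\xi=x_{h'}-Q_{h'}$ and $\zeta=x_3-Q_3-\sigma(x_h-Q_h)$. We call the axis $\{\xi=\zeta=0\}$ of $T$ a hinge, and $\{|\zeta|\le|\xi|\}$ its notch. Within $\cT_{2\ell}$ the notch lies in $\{|x_3-Q_3|\le C_0\ell\}$.

Fix $K>2C_0$, and take $\ell$ such that $[0,L]$ divides into sections $[s,s+6K\ell]$. In each section place five hinges. The first four have $Q=(s+mK\ell)e_3$, $m=1,\dots,4$, and $h=1,1,2,2$. The fifth has $Q=(s+5K\ell)e_3+\frac\ell2e_2$ and $h=1$. The notches are disjoint in $\cT_{2\ell}$. Let $\Sigma_0,\dots,\Sigma_n$ be the consecutive components of $\cT_\ell$ with the notches removed.

Two consecutive components are wedges with a common edge on a hinge. If the two rigid motions in (2) differed at a point of this edge, integration over small circles around it would give $\int|\nabla u|^2\ge c\int_0 d\rho/\rho=\infty$. Their difference is therefore a multiple of the corresponding $T$, and $F(T)=0$. This proves (2).

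To prove (1), fix $\phi=\phi_i$. Let $R(s)$ be the rigid motion with the same value and curl at $se_3$ as $\phi$, plus the multiple of $T_0$ which gives $F(R(s))=F(R_i^0)$. It is smooth in $s$ and agrees with $\phi$ at $se_3$. It equals $R_i^0$ for $s$ near $[0,l_0]$ and $R_i^1$ for $s$ near $[l_1,L]$.

The five rotations of one section satisfy, modulo $T_0$,
\[
T_1-T_2\equiv-K\ell e_2,\qquad T_3-T_4\equiv K\ell e_1,\qquad
T_5-T_1\equiv-\tfrac\ell2e_3+4K\ell e_2+\tfrac{\sigma\ell}2e_1 .
\]
Hence a rigid motion of size $O(\ell)$ on the section, with gradient $O(1)$, is a combination of $T_0,\dots,T_5$ with bounded coefficients. Apply this to $R(s+6K\ell)-R(s)$. Since $F$ annihilates this motion, the coefficient of $T_0$ vanishes:
\[
R(s+6K\ell)-R(s)=\sum_{m=1}^5\theta_mT_m,\qquad|\theta_m|\le C .
\]
We have $T_m=\curl\Psi_m$, where $\Psi_m$ is $-\frac12d_m$ times the squared distance to the hinge. Let $Z$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. On the part of $\cT_{2\ell}$ over the section define
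\[
v=R(s)+\sum_{m=1}^5\theta_m\curl\big(Z(\zeta_m/|\xi_m|)\Psi_m\big).
\]
These pieces form a Lipschitz solenoidal field in $\cT_{2\ell}$ which is rigid on each $\Sigma_m$. The difference $f=v-\phi$ satisfies $|f|\le C\ell$ and $|\nabla f|\le C$, and it vanishes unless $l_0<x_3<l_1$. Further, $f=\curl A$ with
\[
A=\Big(0,\ \int_0^{x_1}f_3(s,x_2,x_3)\,ds,\ \int_0^{x_2}f_1(0,s,x_3)\,ds-\int_0^{x_1}f_2(s,x_2,x_3)\,ds\Big),
\]
and $|A|\le C\ell^2$, $|\nabla A|\le C\ell$. Take a standard cut-off $\chi(x_1,x_2)$ between $(-\ell,\ell)^2$ and $(-2\ell,2\ell)^2$. Then $\tilde\phi=\phi+\chi f+\nabla\chi\times A$ has the required properties.
\end{proof}

\begin{lemma}\label{l:incl}
Let $O$ be a bounded Lipschitz domain and let $\phi_1,\dots,\phi_N$ be smooth and solenoidal on $\overline O$. Put $Z=\operatorname{span}\{\phi_i\}+\cR$ and let $\eta>0$. There are an open set $\Sigma\Subset O$, a bounded function $\nu\ge1$ with $\nu=1$ outside $\Sigma$, and Lipschitz solenoidal fields $\tilde\phi_i$, such that
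\begin{equation}\label{incl1}
\operatorname{supp}(\tilde\phi_i-\phi_i)\Subset O,\qquad\|\tilde\phi_i-\phi_i\|_{W^{1,p}}\le\eta,\qquad D\tilde\phi_i=0\ \text{ on }\Sigma,
\end{equation}
and
\begin{equation}\label{incl2}
\dist_{L^p(O)}(u,Z)\le\eta\Big(\int_O\nu|Du|^p\Big)^{1/p}\qquad\text{for all }u\in W^{1,p}(O).
\end{equation}
The function $\nu$ can be chosen smooth, or two-valued.
\end{lemma}

\begin{proof}
It suffices to prove the statement with a fixed multiple of $\eta$.

\emph{Step 1: finitely many conditions.} The fields $g\in C_c^\infty(O)$ orthogonal to $Z$ have common kernel $Z$. By Korn's inequality and Rellich's theorem, there are finitely many of them, $g_1,\dots,g_J$, such that
\begin{equation}\label{fin}
\dist_{L^p}(u,Z)\le\eta\|Du\|_p+C_1\sum_{l=1}^J\Big|\int g_l\cdot u\Big| .
\end{equation}
Cover a fixed large compact subset of $O$ by cubes of a grid with small mesh $\varrho$. In each cube place, in a periodic pattern, $J$ balls of radius $\theta\varrho$ whose closed concentric triples are disjoint. This gives $J$ families of balls, of total volume at most $CJ\theta^3$. The small number $\theta$ is fixed before $\varrho$.

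To the ball of the $l$-th family with centre $Q$ assign the vector $f_Q=\varrho^3g_l(Q)$. Let
\[
G_l(u)=\sum_Qf_Q\cdot u_Q,
\]
where $u_Q$ is the mean of $u$ over that ball. Poincar\'e's inequality in the cubes gives $|G_l(u)-\int g_l\cdot u|\le C_\theta\varrho\|u\|_{W^{1,p}}$. In the definition of $f_Q$ we add to $g_l$ a combination, with coefficients $O(\varrho)$, of fixed test fields dual to a basis of $Z$. In this way we arrange that
\begin{equation}\label{bal}
\sum_Qf_Q\cdot\phi(Q)=0\qquad\text{for all }\phi\in Z .
\end{equation}
In particular $G_l$ vanishes on $\cR$. For small $\varrho$, Korn's inequality and \eqref{fin} now give
\begin{equation}\label{fin2}
\dist_{L^p}(u,Z)\le2\eta\|Du\|_p\qquad\text{if }G_1(u)=\dots=G_J(u)=0 .
\end{equation}

\emph{Step 2: closed chains.} Choose $J$ disjoint simple closed polygons in $O$, the $l$-th having the centres of the $l$-th family among its vertices. We do this so that each closed tripled ball is met only by the two edges issuing from its centre. Around the remaining vertices put further balls with the same properties and of negligible total volume, and give them $f_Q=0$.

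Let $Q_1,\dots,Q_n,Q_{n+1}=Q_1$ be the vertices of one polygon and $f_m=f_{Q_m}$. Choose a vector $\mathbf m$ orthogonal to none of the edges, and define on $\cR$
\[
F_m(R)=\mathbf m\cdot\curl R+\sum_{i=1}^mf_i\cdot R(Q_i),\qquad m=0,\dots,n .
\]
By \eqref{bal}, $F_n=F_0$. We take $|\mathbf m|$ so large that $F_m$ does not annihilate the rotation about the edge $Q_mQ_{m+1}$.

For $\phi=\phi_i$ choose $R_m=\phi(Q_m)+\omega_m\times(x-Q_m)$ such that
\[
F_m(R_m)=\sum_{k\le m}f_k\cdot\phi(Q_k).
\]
This is one linear equation for $\omega_m$. For large $|\mathbf m|$ it has a solution with $|\omega_m|\le1$. With $R_{n+1}=R_1$ we obtain
\[
F_m(R_{m+1})=F_m(R_m)\qquad(m=1,\dots,n),
\]
where \eqref{bal} is used for $m=n$.

Modify $\phi$ inside the tripled ball about $Q_m$ so that it equals $R_m$ on the doubled ball. For this, cut off the vector potential $\int_0^1s(R_m-\phi)(Q_m+sy)\times y\,ds$, where $y=x-Q_m$. The modified field is smooth and solenoidal. Its gradient is bounded by a constant depending only on $\phi$. The change in $W^{1,p}$ is thus at most $\eta$ if $\theta$ and the additional balls are small.

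Now apply Lemma~\ref{l:rod}, with $F=F_m$, along each edge $Q_mQ_{m+1}$. The segment is the part of the edge outside the two balls of half radius, and $[l_0,l_1]$ corresponds to the part outside the two balls themselves. For small $\ell$ the rods are disjoint, and they change the fields by at most $\eta$ in $W^{1,p}$. Let $\Sigma$ be the union of all the balls and polyhedra. Then \eqref{incl1} holds.

\emph{Step 3: the constraint.} Let $u\in W^{1,p}(O)$ with $Du=0$ on $\Sigma$, and let $R_m$ now denote its rigid motion on the ball about $Q_m$. The first and last polyhedra of each rod lie in the balls. Hence Lemma~\ref{l:rod}(2) gives $F_m(R_m-R_{m+1})=0$. Summation yields
\[
0=\sum_{m=1}^n(F_m-F_{m-1})(R_m)=\sum_{m=1}^nf_m\cdot R_m(Q_m)=G_l(u).
\]
So the estimate in \eqref{fin2} holds for $u$.

Let $\varsigma\ge0$ be bounded and positive exactly on $\Sigma$; it may be smooth, or the indicator function of $\Sigma$. Another application of Rellich's theorem gives
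\[
\dist_{L^p}(u,Z)\le3\eta\|Du\|_p+C_2\|\varsigma^{1/p}Du\|_p\qquad\text{for all }u\in W^{1,p}(O).
\]
It remains to put $\nu=1+\Lambda\varsigma$ with $\Lambda$ large.
\end{proof}

\subsection{The modes}
Three large parameters $M,\lambda,\gamma$ will be chosen in this order. Constants $c,C$ depend only on $p$. Constants $C_M,C_\lambda,C_\gamma$ may also depend on the indicated parameter and on those before it. Put
\[
\alpha=\frac{p-1}{3-p},\qquad\kappa=\lambda^{\alpha-3/2},\qquad\mu=\lambda^{1+\alpha},\qquad
\vartheta=\mu\lambda^{-3/p},\qquad\eps=e^{-\gamma\kappa^2}.
\]
The condition $p<11/5$ says exactly that $\alpha<3/2$, so that $\kappa$ is small when $\lambda$ is large. We note that
\begin{equation}\label{exp}
\vartheta^p=\kappa^2\mu,\qquad\lambda\le\vartheta^p\le\lambda^{5/2},\qquad\vartheta^{p-1}\le\kappa\mu .
\end{equation}

Fix three smooth solenoidal fields supported in $B_{1/20}$. Let $\psi_2=f(|x|)\,e_1\times x$, with $f(0)>0$ and $\|\psi_2\|_2=1$. Let $E=\operatorname{diag}(2,-1,-1)$ and $\psi_1=\frac13\curl(\chi(|x|)Ex\times x)$, where $\chi=1$ on the support of $\psi_2$; there $\psi_1=Ex$. Let $\psi_3$ be a shrunken copy of $\psi_2$ with $\|\psi_3\|_2=1$. Then $c_3>c_2$, where $c_i=\|D\psi_i\|_p^p$.

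Under the reflection $x_3\mapsto-x_3$, the vector field $\psi_1$ is even and $\psi_2$ is odd. Hence $(\psi_1,\psi_2)=0$, and the convex $C^2$ function
\[
g(s,t)=\tfrac1p\|sD\psi_1+tD\psi_2\|_p^p
\]
is even in each variable. Using also $\psi_2\cdot E\psi_2=-|\psi_2|^2$, we find for $U=s\psi_1+t\psi_2$
\begin{equation}\label{tri}
b(U,U,\psi_1)=t^2,\qquad b(U,U,\psi_2)=-st .
\end{equation}

Take six disjoint balls of radius $1/20$. The first five lie compactly in $\{1/2<|x|<1\}$, and the sixth is centred on the unit sphere. Let $\mathcal F[a,y,z,a']$ be the field which on these balls equals, respectively, the translates of
\[
y\psi_1+z\psi_2,\quad-a'\psi_1+z\psi_2,\quad-\eps z\psi_1+y\psi_2,\quad(a-y)\psi_3,\quad(a+y)\psi_2,\quad a\psi_2 ,
\]
and which vanishes elsewhere. To a sequence $X=(X_k)_{k\in\mathbb Z}$, $X_k=(a_k,y_k,z_k)$, we assign
\[
\Phi(X)(x)=\sum_{k\in\mathbb Z}\lambda^{\alpha k}\mathcal F[a_k,y_k,z_k,\kappa a_{k+1}](\lambda^kx).
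\]
For $\lambda>4$ the terms have disjoint supports. Put $m_1=3+\|\psi_1\|_2^2$, $m_2=2+\eps^2\|\psi_1\|_2^2$, and
\[
e_k^2=m_1a_k^2+m_1y_k^2+m_2z_k^2,\qquad
n_k^2=m_1y_k^2+m_2z_k^2+m_1\kappa^2a_{k+1}^2,\qquad
\|X\|^p=\sum_k\vartheta^{pk}e_k^p .
\]
Then
\begin{equation}\label{norms}
\|\Phi(X)\|_2^2=\sum_k\kappa^{2k}e_k^2,\qquad c\|X\|\le\|D\Phi(X)\|_p\le C\|X\| .
\end{equation}
The shift $(\tau X)_k=X_{k+1}$ corresponds to scaling: $\Phi(\tau X)(x)=\lambda^{-\alpha}\Phi(X)(x/\lambda)$. We write $X^{\ge k}$, $X^{\le k}$, $X^{>k}$ for truncated sequences.

The Galerkin equations
\begin{equation}\label{gal}
(\partial_tU,\Phi(Z))+\gamma b(U,U,\Phi(Z))+\int S_0(DU):D\Phi(Z)=0,\qquad U=\Phi(X(t)),
\end{equation}
for all finitely supported $Z$, become by \eqref{tri} the system
\begin{equation}\label{ode}
\begin{aligned}
m_1\dot a_k&=\mu^{k-1}\kappa^{-1}\big(\gamma z_{k-1}^2-\partial_4P_{k-1}\big)-\mu^k\partial_1P_k,\\
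m_1\dot y_k&=-\mu^k\big(\gamma z_k^2+\gamma\eps y_kz_k+\partial_2P_k\big),\\
m_2\dot z_k&=\mu^k\big(\gamma(y_k-\kappa a_{k+1})z_k+\gamma\eps y_k^2-\partial_3P_k\big).
\end{aligned}
\end{equation}
Here the index $k$ on $P$ means evaluation at $(a_k,y_k,z_k,\kappa a_{k+1})$, and
\[
P(a,y,z,a')=g(y,z)+g(a',z)+g(\eps z,y)+\tfrac{c_3}p|a-y|^p+\tfrac{c_2}p\big(|a+y|^p+|a|^p\big).
\]
Let $\rho=|(a,y,z,a')|$. Since $g$ is convex, homogeneous and even in each variable,
\begin{equation}\label{P}
\begin{gathered}
|\nabla P|\le C\rho^{p-1},\qquad a\,\partial_1P+y\,\partial_2P\ge0,\qquad a'\partial_4P\ge0,\\
\partial_3P=\varkappa z\ \text{ with }0\le\varkappa\le C\rho^{p-2},\qquad
\big|\partial_2P+(c_3-c_2)a^{p-1}\big|\le C\rho^{p-2}|y|\quad(a>0).
\end{gathered}
\end{equation}

\subsection{The viscosities}
Let $\cA_k=\{\lambda^{-k-1}<|x|<\lambda^{-k}\}$. On $\cA_0$ the field $\Phi(X)$ is a combination of four fixed fields, with coefficients $a_0,y_0,z_0,a_1$. They are linearly independent modulo $\cR$.

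For large $j$ apply Lemma~\ref{l:incl} to these four fields on $O_j=\{1/\lambda<|x|<1-1/j\}$. The tolerance $\eta_j\le1/j$ will be fixed in Lemma~\ref{l:cut}. Put $\nu_j=1$ on the layer $L_j=\{1-1/j\le|x|\le1\}$, and extend $\nu_j$ by $\nu_j(\lambda x)=\nu_j(x)$.

Replacing the four fields by their modifications on every annulus, we obtain a linear map $\tilde\Phi_j$. It commutes with scaling in the same way as $\Phi$, and $D\tilde\Phi_j(X)=0$ wherever $\nu_j\ne1$. Moreover,
\begin{equation}\label{close}
\|\nabla(\tilde\Phi_j(X)-\Phi(X))\|_p\le C_\gamma\eta_j\|X\|,\qquad
\|\tilde\Phi_j(X)-\Phi(X)\|_2\le C_\gamma\eta_j\|\Phi(X)\|_2 .
\end{equation}
We put $\Phi_j(X)=\tilde\Phi_j(X^{\ge-j})$. This field is supported in $\overline B_{\lambda^{j+1}}$.

In the rest of this section $\Omega_j$ and $\delta_j$ are arbitrary bounded domains and numbers with
\begin{equation}\label{adm}
\Omega_j\supset B_{\lambda^{j+2}},\qquad0\le\delta_j\le\lambda^{-2j},
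\end{equation}
and $\cW_j$ is the functional $\cW$ for $\nu_j,\delta_j$. Since $\delta_j^p|B_{\lambda^{j+2}}|\to0$, we have, uniformly on bounded sets of sequences,
\begin{equation}\label{WPhi}
\cW_j(\Phi_j(X))\le C\|X\|^p+o(1).
\end{equation}

\begin{lemma}\label{l:comp}
Let $h_j\in V_p(\Omega_j)$ and $\cW_j(h_j)\le\beta$. Then a subsequence converges weakly in $W^{1,p}_{\rm loc}(\rr^3)$, and every such limit has the form $\Phi(H)$ with $\|H\|^p\le C\beta$.
\end{lemma}

\begin{proof}
By \eqref{sob} there are weak limits, and they belong to $L^{p^*}(\rr^3)$. By \eqref{incl2} and scaling, on each $\cA_k$ a limit is a combination of the four fields plus a rigid motion.

The traces from the two sides of the sphere $|x|=\lambda^{-k}$ agree. Only a copy of the sixth ball meets this sphere. Comparing traces outside that ball, we see that the two rigid motions coincide. Comparing them inside it, we see that the two values of $a_k$ coincide. So the limit is $\Phi(H)+R$ with a single $R\in\cR$. It equals $R$ on a fixed portion of each annulus, whence $R=0$. The bound follows from \eqref{norms}.
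\end{proof}

The layer $L_j$ contains no inclusions. This allows us to cut off with a constant independent of the contrast.

\begin{lemma}\label{l:cut}
Let the numbers $\eta_j$ be small enough. Then there are linear maps $\Pi_j$, taking solenoidal $h\in W^{1,p}_{\rm loc}(\rr^3)$ to solenoidal fields supported in $\overline B_\lambda$, such that:
\begin{enumerate}
\item $\Pi_jh-h$ is a rigid motion in $B_{1-1/j}$. Outside this ball, $D\Pi_jh=0$ wherever $\nu_j\ne1$, and
\[
\int_{|x|>1-1/j}|\nabla\Pi_jh|^p\le C_\gamma\int_{\cA_0}\nu_j|Dh|^p;
\]
\item if $h_j\rightharpoonup\Phi(H)$ as in Lemma~\ref{l:comp}, then $\Pi_jh_j\to\Phi(H^{\ge0})$ in $L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi(X)+R$ be the projection of $h$, in $L^2(O_j)$, onto the span of the four fields and $\cR$. Here $X$ has only the entries $a_0,y_0,z_0,a_1$. Put $f=h-\tilde\Phi_j(X)-R$ and $I^p=\int_{\cA_0}\nu_j|Dh|^p$. By Korn's inequality, \eqref{incl1} and \eqref{incl2},
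\[
|X|+\|f\|_{W^{1,p}(\cA_0)}\le C_\gamma I,\qquad\|f\|_{L^p(O_j)}\le C_\gamma\eta_jI .
\]
The trace $f_0$ of $f$ on the sphere $|x|=1-1/j$ therefore has $L^p$ norm at most $C_\gamma\eta_j^{1/p'}I$.

Let $s=|x|-1+1/j$ and $N\ge1$. Take $\chi=1$ for $s<e^{-N}/(2j)$, $\chi=0$ for $s>1/(2j)$, and $\chi=-N^{-1}\log(2js)$ in between. Hardy's inequality, applied to $f-f_0$ along rays, gives
\[
\big\||f||\nabla\chi|\big\|_p\le C_\gamma\big(N^{-1}+je^N\eta_j^{1/p'}\big)I .
\]
Since $f$ is solenoidal in $\rr^3$, the function $f\cdot\nabla\chi$ has mean zero on $L_j$. Let $f_1\in W_0^{1,p}(L_j)$ be the Bogovski\u\i{} solution of $\diver f_1=f\cdot\nabla\chi$, see \cite[Section III.3]{Ga}. The norm of this solution operator depends only on $j$ and $p$. Choosing first $N$ large and then $\eta_j$ small, we get $\||f||\nabla\chi|\|_p+\|\nabla f_1\|_p\le I$. Define
\[
\Pi_jh=\chi f-f_1+\tilde\Phi_j(X).
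\]
This equals $h-R$ in $B_{1-1/j}$ and $\tilde\Phi_j(X)$ outside $B_1$, so (1) holds.

In the situation of (2), $R\to0$ and $X$ tends to the corresponding entries of $H$. The fields $\Pi_jh_j$ are bounded in $W^{1,p}$, and they converge to $\Phi(H^{\ge0})$ away from the unit sphere. This gives (2).
\end{proof}

\begin{lemma}\label{l:far}
Let $h_j^0\in V_p(\Omega_j)$, with $\cW_j(h_j^0)$ bounded and $h_j^0\rightharpoonup0$ in $W^{1,p}_{\rm loc}$. Let $h_j$ be the solutions of \eqref{flow} with these data. Then, along a subsequence, $h_j\to0$ strongly in $L^p(0,T;W^{1,p}(B_R))$ for every $R$.
\end{lemma}

\begin{proof}
By \eqref{flow} and Lemma~\ref{l:comp} we may assume that $h_j(t)\rightharpoonup\Phi(H(t))$ for every $t$. Here $H(0)=0$, and $\partial_th_j\rightharpoonup\partial_t\Phi(H)$ in $L^2((0,T)\times\rr^3)$. We may also assume that the limits
\[
\omega_K=\lim_{j\to\infty}\int_0^T\cW_j(h_j;\cA_{-K}\cup\cA_{-K-1})\,dt
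\]
exist. They are summable in $K$.

Test \eqref{flow} with the cut-off of $h_j$ from Lemma~\ref{l:cut}, rescaled to the radius $\lambda^K$. The modes are orthogonal in $L^2$. Hence, by part (2) of that lemma, the term with the time derivative converges to $\frac12\|\Phi(H^{\ge-K}(t))\|_2^2$. Part (1) then gives
\[
\tfrac12\|\Phi(H^{\ge-K}(t))\|_2^2+\limsup_{j\to\infty}\int_0^t\!\!\int_{B_{\lambda^K/2}}|Dh_j|^p\le C_\gamma\omega_K .
\]
Let $K\to\infty$. We find that $H=0$ and that $Dh_j\to0$ locally in $L^p$. Korn's inequality finishes the proof.
\end{proof}

\section{Proof of the main theorem}\label{s:PRF}\label{s:prf}

The proof rests on two lemmas. Lemma~\ref{l:ode} describes one stage of the cascade for the system \eqref{ode}. Lemma~\ref{l:step} transfers this description to weak solutions.

The mechanism is as follows. Friction with $a_0$ makes $y_0$ grow at a rate of order $a_0^{p-1}$. The variable $z_0$ is seeded at size $\eps$ and amplified at the rate $\gamma y_0$. It becomes large when $\int y_0\,dt$ reaches the order $\kappa^2$, and then it abruptly moves energy from $y_0$ to $a_1$. The outcome is that $a_1$ has order $a_0^{(p-1)/2}$. Since $(p-1)/2<1$, the amplitude stays in a fixed range from stage to stage.

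Let $\cB$ be the set of sequences with $\|X\|<\infty$ and
\[
\begin{gathered}
a_0\ge1/M,\qquad n_k\le M\kappa\,\vartheta^{-k-1}\quad(k\le-1),\\
|y_0|\le\gamma^{-1/2},\qquad-\eps^{5/4}\le z_0\le\eps^{1/2},\qquad e_k\le\eps^{3/2}\mu^{-k}\quad(k\ge1).
\end{gathered}
\]
Let $\cK$ be the set given by
\[
a_0\ge2/M,\qquad n_k\le\tfrac12M\kappa\,4^{-k-1}\quad(k\le-1),
\]
and by the second line above with all bounds halved. For large $\lambda$, the set $\cK$ is a nonempty subset of $\cB$ and is compact in the norm $\|\cdot\|$.

\begin{lemma}\label{l:ode}
Let $M$, $\lambda$, $\gamma$ be successively large enough. For every datum in $\cB$ there are $T\in[\kappa/C_M,2M\kappa]$ and a solution $Y$ of \eqref{ode} on $[0,T]$ with the following properties.
\begin{enumerate}
\item On $[0,T]$ we have $a_0\ge1/(2M)$ and $\|\nabla\Phi(Y)\|_\infty+\|\partial_t\Phi(Y)\|_2\le C_\gamma$.
\item For $k\le-1$ we have $n_k(t)\le n_k(0)+\kappa$ and $\vartheta^k|\dot Y_k|\le C_\gamma\lambda^{3k/p}$.
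\item For $t\in[T-\gamma^{-2},T]$, the sequence $\tau Y(t)$ satisfies all the inequalities defining $\cK$, except possibly those for $n_k$ with $k\le-2$.
\end{enumerate}
The curve $Y$ is continuous in the norm $\|\cdot\|$.
\end{lemma}

\begin{proof}
The estimates below also hold for the finite systems obtained by setting $Y_k=0$ for $|k|>N$, uniformly in $N$. The solution is a limit of these, by the Arzel\`a--Ascoli theorem.

Put $q=p-1<2$. We use a continuity argument on a subinterval of $[0,2M\kappa]$, under the hypotheses
\begin{equation}\label{boot}
\begin{gathered}
n_k\le2M\kappa\vartheta^{-k-1}\ \ (k\le-1),\qquad n_0\le M^3\kappa,\\
|y_1|\le1,\qquad|z_1|\le\eps^{4/5},\qquad e_k\le2\eps^{3/2}\mu^{-k}\ \ (k\ge2).
\end{gathered}
\end{equation}
They hold strictly at $t=0$, and each of them will be improved.

\emph{Step 1: large scales.} The terms with $\gamma$ cancel in $\dot n_k$, so
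\begin{equation}\label{nk}
|\dot n_k|\le C\mu^k|\nabla P_k|+C\kappa\mu^{k+1}|\nabla P_{k+1}| .
\end{equation}
For $k\le0$, \eqref{boot} gives $e_k\le CM\vartheta^{-k}$ and $|\nabla P_k|\le C_M\vartheta^{-kq}$. By \eqref{exp}, for $k\le-1$ we get $|\dot n_k|\le C_M\kappa$. Thus $n_k$ changes by at most $C_M\kappa^2\le\kappa$.

In the equation for $a_0$ the term with $\gamma$ is nonnegative, and the other terms are bounded by $C_M$. Therefore
\[
1/(2M)\le a_0\le2M .
\]
Inserting the bounds for $e_k$ into \eqref{ode} gives $|\dot Y_k|\le C_\gamma(\mu/\vartheta^2)^k$ for $k\le-1$. This proves (2).

\emph{Step 2: small scales.} By \eqref{P}, the viscous terms do not increase $e_k$. Hence
\begin{equation}\label{ek}
\dot e_k\le C_\lambda\gamma\mu^k\big(z_{k-1}^2+|a_{k+1}||z_k|\big).
\end{equation}
For $k\ge2$ it follows that
\begin{equation}\label{tail}
e_k(t)\le e_k(0)+C_\lambda\gamma\eps^{8/5}\mu^{-k}\le\tfrac32\eps^{3/2}\mu^{-k}.
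\end{equation}
The equation for $z_1$ can be read as a linear one, with the source $\mu\gamma\eps y_1^2\ge0$. It shows that
\begin{equation}\label{z1}
-C_\lambda\eps^{3/2}\le z_1\le C_\lambda\gamma\eps\qquad\text{as long as }\gamma\int_0^t|y_1|\le C_\lambda .
\end{equation}
The last condition will be checked in the next two steps.

\emph{Step 3: the slow phase.} Let $[0,T_0]$ be the maximal subinterval of $[0,M\kappa]$ on which $|z_0|\le1/\gamma$. There \eqref{ek} gives $e_1\le C_\lambda/\gamma$. Since $|y_0|\le M^3\kappa$ and $\kappa$ is small depending on $M$, the last inequality of \eqref{P} gives
\begin{equation}\label{ydot}
cM^{-q}\le\dot y_0\le CM^q .
\end{equation}
In particular $n_0\le CM^{q+1}\kappa$, which improves \eqref{boot}.

Put $\Theta(t)=m_2^{-1}\int_0^ty_0$. The equation for $z_0$ gives $z_0=e^{\Gamma}I$, where
\[
|\Gamma-\gamma\Theta|\le C_\lambda,\qquad I(t)=z_0(0)+\frac{\gamma\eps}{m_2}\int_0^ty_0^2e^{-\Gamma} .
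\]
By \eqref{ydot} and $|y_0(0)|\le\gamma^{-1/2}$, we have $\Gamma\ge-C_\lambda$ throughout, and $\Gamma\le C_\lambda$ for $t\le\gamma^{-1/2}$. Thus $|I|\le2\eps^{1/2}$ and $T_0>\gamma^{-1/2}$. Also, \eqref{ydot} implies $\int_0^{\gamma^{-1/2}}y_0^2\ge\gamma^{-3/2}/C_M$. Therefore
\[
I(t)\ge\gamma^{-1/2}\eps/C_\lambda-\eps^{5/4}\ge\eps^{5/4}\qquad\text{for }t\ge\gamma^{-1/2}.
\]
Recall that $\eps=e^{-\gamma\kappa^2}$. It follows that $|z_0|<1/\gamma$ while $\Theta\le\kappa^2/3$, and that $\Theta<2\kappa^2$ on $[0,T_0]$.

If $T_0$ were equal to $M\kappa$, then \eqref{ydot} would give $\Theta(T_0)\ge cM^{2-q}\kappa^2$. This is impossible for large $M$. Hence $z_0(T_0)=1/\gamma$ and $\kappa^2/3\le\Theta(T_0)\le2\kappa^2$.

Let $y_*=y_0(T_0)$. From $y_*^2=y_0(0)^2+2\int_0^{T_0}y_0\dot y_0$, \eqref{ydot} and $y_0\ge-\gamma^{-1/2}$ we obtain
\begin{equation}\label{ystar}
cM^{-q/2}\kappa\le y_*\le CM^{q/2}\kappa,\qquad T_0\ge\kappa/C_M .
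\end{equation}

\emph{Step 4: the fast phase.} Continue until the first time $T$ at which $\kappa a_1=y_*/4$, but not beyond $T_0+\gamma^{-3/4}$. By \eqref{boot}, the viscous terms in the equations for $y_0,z_0,a_1,y_1$ are bounded by $C_\lambda$. The terms $\gamma z_0^2$ cancel in $\dot y_0+\kappa\dot a_1$. Together with \eqref{nk}, this gives on $[T_0,T]$
\begin{equation}\label{fast}
|y_0+\kappa a_1-y_*|+|n_0-\sqrt{m_1}\,y_*|+|y_1|\le C_\lambda\gamma^{-3/4}.
\end{equation}
So \eqref{z1} remains applicable, and all of \eqref{boot} is improved.

Moreover $y_0-\kappa a_1\ge y_*/3$, and hence $\dot z_0\ge c\gamma y_*z_0$. Since $z_0(T_0)=1/\gamma$ and $z_0$ is bounded, this cannot last for the time $\gamma^{-3/4}$. Therefore $\kappa a_1(T)=y_*/4$.

\emph{Step 5: conclusion.} We have $|\dot a_1|\le C_\lambda\gamma$. For large $M$ and $t\in[T-\gamma^{-2},T]$, \eqref{ystar} and \eqref{fast} thus give
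\[
a_1\ge cM^{-q/2}\ge2/M,\qquad n_0\le CM^{q/2}\kappa\le\tfrac12M\kappa,\qquad|y_1|\le\tfrac12\gamma^{-1/2}.
\]
With \eqref{z1} and \eqref{tail}, this proves (3).

The bound on $\nabla\Phi(Y)$ holds because $\mu^ke_k\le C_\lambda$ for all $k$. For the time derivative we use \eqref{norms}. We have $|\dot Y_k|\le C_\gamma$ for $k\ge0$, and $\kappa^k|\dot Y_k|\le C_\gamma\lambda^{(6/p-5/2)k}$ for $k<0$, where $6/p>5/2$. Continuity in $\|\cdot\|$ follows from (2) and \eqref{tail}.
\end{proof}

We fix $M$ as in Lemma~\ref{l:ode}. Given $\beta>0$ and $j$, we say that $u_0\in V_p$ is \emph{prepared} (for the value $\delta$) if
\[
\int\nu_jW_\delta\big(Du_0-D\Phi_j(X)\big)<\beta\qquad\text{for some }X\in\cK .
\]

\begin{lemma}\label{l:step}
There are $\lambda,\gamma,\beta$ and $j$ with the following property. Let $\Omega\supset B_{\lambda^{j+2}}$ be bounded and $\delta\le\lambda^{-2j}$. Let $u$ be a Leray--Hopf solution on $(0,2M\kappa)$, for the parameters $\nu_j,\delta,\gamma$, whose datum is prepared for $\delta$. Then there is $t_1\in[\kappa/C_M,2M\kappa]$ such that:
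\begin{enumerate}
\item \eqref{ei} holds for $s=t_1$, and $\lambda^{-\alpha}u(t_1,\cdot/\lambda)$ is prepared for $\delta/\mu$;
\item $\|u(t)\|_{L^2(B_2)}\ge1/(4M)$ for all $t\in[0,t_1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $\lambda$ so large that Lemma~\ref{l:ode} applies and $\vartheta^p$ exceeds twice the constant $C$ in \eqref{last} below. That constant depends only on $p$. Next we fix $\gamma$, and then a small $\beta$.

Suppose that the assertion fails for all large $j$, with counterexamples $u_j,\Omega_j,\delta_j$. We pass to subsequences without further mention.

\emph{Step 1: splitting the data.} Since $\cK$ is compact, \eqref{WPhi} gives a single $X\in\cK$ such that $\cW_j(u_j(0)-\Phi_j(X))\le C\beta$. By Lemma~\ref{l:comp},
\[
u_j(0)-\Phi_j(X)\rightharpoonup\Phi(H),\qquad\|H\|\le C\beta^{1/p}.
\]
Put $h_j^0=u_j(0)-\Phi_j(X+H)$. Then $h_j^0\rightharpoonup0$ and $\cW_j(h_j^0)\le C\beta$. Let $h_j$ be the corresponding solutions of \eqref{flow}. They satisfy $\cW_j(h_j(t))\le C\beta$, and Lemma~\ref{l:far} applies to them.

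We have $e_k(H)+n_k(H)\le C_1\beta^{1/p}\vartheta^{-k}$, with $C_1$ depending only on $p$. Let $K_+$ and $K_-$ be the largest integers with
\[
C_1\beta^{1/p}\lambda^{3K_+/p}\le\tfrac12\eps^{3/2},\qquad C_1\beta^{1/p}\vartheta^{K_-}\le\kappa .
\]
For small $\beta$ the sequence $X+H^{\le K_+}$ belongs to $\cB$. Let $Y$ and $T$ be given by Lemma~\ref{l:ode} for this datum. Set
\[
U=\Phi(Y),\qquad U_j=\Phi_j(Y),\qquad v_j=U_j+h_j,\qquad w_j=u_j-v_j .
\]
Then $w_j(0)=\Phi_j(H^{>K_+})$. Since $\kappa/\vartheta=\lambda^{3/p-5/2}$, we get from \eqref{norms}
\begin{equation}\label{w0}
\|w_j(0)\|_2^2\le C_\gamma\beta^{2/p}\lambda^{-(5-6/p)K_+}\le C_\gamma\beta^{5/3}.
\end{equation}

\emph{Step 2: the relative energy.} We apply \eqref{rel} with $v=v_j$. By \eqref{flow}, and because $DU_j=0$ wherever $\nu_j\ne1$, the bracket in \eqref{rel} equals $\gamma b(h_j,h_j,w_j)+A_j+B_j$, where
\begin{align*}
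A_j&=(\partial_tU_j,w_j)+\gamma b(U_j,U_j,w_j)+\int S_{\delta_j}(DU_j):Dw_j,\\
B_j&=\gamma b(U_j,h_j,w_j)+\gamma b(h_j,U_j,w_j)\\
&\qquad+\int\big(S_{\delta_j}(DU_j+Dh_j)-S_{\delta_j}(DU_j)-S_{\delta_j}(Dh_j)\big):Dw_j .
\end{align*}
For large $j$ we have $\|\nabla(v_j-U)\|_p\le C\beta^{1/p}$, while $\|\nabla U\|_\infty\le C_\gamma$. Hence, by \eqref{sob},
\begin{align*}
\gamma|b(w_j,v_j,w_j)|&\le C_\gamma\|w_j\|_2^2+C_\gamma\beta^{1/p}\|\nabla w_j\|_p^2,\\
\gamma|b(h_j,h_j,w_j)|&\le C_\gamma\beta^{2/p}\big(\|w_j\|_2+\|\nabla w_j\|_p\big).
\end{align*}
We absorb the gradients by Young's inequality. This leaves the powers $\beta^{4/p}$, $\beta^{2/(p-1)}$ and, if $p>2$, $\beta^{1/(p-2)}$. For $p=2$ the term with $\|\nabla w_j\|_p^2$ is absorbed because $\beta$ is small. All three exponents exceed $5/3$. With \eqref{w0} we arrive at
\begin{equation}\label{gron}
\tfrac12\|w_j(t)\|_2^2+c\int_0^t\cW_j(w_j)\le C_\gamma\beta^{5/3}+C_\gamma\int_0^t\|w_j\|_2^2-\int_0^t(A_j+B_j).
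\end{equation}
Both $A_j$ and $B_j$ are bounded by a constant times $\|w_j\|_2+\|\nabla w_j\|_p$. So Gronwall's lemma shows first that the left side of \eqref{gron} is bounded in $j$. Let $w$ be the weak limit of $w_j$. Applying Lemma~\ref{l:comp} to averages in time, we see that $w(t)=\Phi(Z(t))$ for almost every $t$.

By \eqref{close}, \eqref{adm} and Lemma~\ref{l:ode}, the convergences
\[
\partial_tU_j\to\partial_tU\ \text{ in }L^2,\qquad U_j\cdot\nabla U_j\to U\cdot\nabla U\ \text{ in }L^{r'},\qquad
S_{\delta_j}(DU_j)\to S_0(DU)\ \text{ in }L^{p'}
\]
hold boundedly for almost every $t$. Thus $\int_0^tA_j$ converges to the time integral of the left side of \eqref{gal}, tested with $w$. This is zero, since finite sums of modes approximate $w(t)$ in $L^2$, and their gradients approximate $\nabla w(t)$ in $L^p$.

Next, $U_j$ in $L^{p^*}$ and $\nabla U_j$ in $L^p$ are uniformly small outside a large ball. Inside that ball $h_j\to0$ strongly, by Lemma~\ref{l:far}. Globally, $h_j$ is bounded in $L^{p^*}$ and $\nabla h_j$ in $L^p$. Hence $U_j\cdot\nabla h_j$ and $h_j\cdot\nabla U_j$ tend to zero in $L^p(0,T;L^{r'})$, and $\min\{|DU_j|,|Dh_j|\}$ tends to zero in $L^p$. By the last inequality of \eqref{W}, $\int_0^tB_j\to0$.

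These convergences are uniform in $t$, by equicontinuity. A second use of Gronwall's lemma gives, for large $j$,
\begin{equation}\label{small}
\sup_{[0,T]}\|w_j\|_2^2+\int_0^T\cW_j(w_j)\le C_\gamma\beta^{5/3}.
\end{equation}

\emph{Step 3: the new datum.} Since $a_0\ge1/(2M)$, we have $\|U(t)\|_{L^2(B_2)}\ge1/(2M)$. Also $\|h_j(t)\|_{L^2(B_2)}\le C\beta^{1/p}$. So \eqref{small} gives assertion (2) on $[0,T]$ if $\beta$ is small.

By \eqref{small} we can choose $t_1\in[T-\gamma^{-2},T]$, depending on $j$, such that \eqref{ei} holds for $s=t_1$ and $\cW_j(w_j(t_1))\le C_\gamma\beta^{5/3}$. Define $X^*$ by taking the triples $(y_k,z_k,a_{k+1})$ from $Y(t_1)$ for $k\ge-K_-$, and from $X$ for $k<-K_-$. For $-K_-\le k\le-1$, Lemma~\ref{l:ode}(2) and the choice of $K_-$ give
\[
n_k(X^*)\le n_k(X)+2\kappa\le\tfrac12M\kappa\,4^{-k}.
\]
The same bound is clear for $k<-K_-$. With Lemma~\ref{l:ode}(3), this shows that $\tau X^*\in\cK$. Furthermore, by Lemma~\ref{l:ode}(2) and \eqref{exp},
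\[
\|Y(t_1)-X^*\|\le\|H\|+C_\gamma\lambda^{-3K_-/p}\le C\beta^{1/p}+C_\gamma\beta^{6/(5p)}.
\]
Now $u_j(t_1)-\Phi_j(X^*)=w_j(t_1)+h_j(t_1)+\Phi_j(Y(t_1)-X^*)$. For small $\beta$ and large $j$ we obtain
\begin{equation}\label{last}
\cW_j\big(u_j(t_1)-\tilde\Phi_j((X^*)^{\ge-j+1})\big)\le C\beta .
\end{equation}
Here we have also dropped the entry $X^*_{-j}$, whose norm tends to zero.

The scaling in (1), with $\delta$ replaced by $\delta/\mu$, divides $\cW_j$ by $\vartheta^p$. It takes $\tilde\Phi_j((X^*)^{\ge-j+1})$ to $\Phi_j(\tau X^*)$. By the choice of $\lambda$, the rescaled field is prepared. Thus $u_j$ is not a counterexample when $j$ is large, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take the parameters of Lemma~\ref{l:step} and put $\nu=\nu_j$. Let $A_n=\gamma^{-1/(3-p)}\lambda^{-\alpha n}$. If $u$ is a Leray--Hopf solution of \eqref{eq} and \eqref{ei} holds for $s=t_n$, then
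\[
u_n(t,x)=A_n\,u\big(t_n+\gamma A_n\lambda^{-n}t,\ \lambda^{-n}x\big)
\]
is a Leray--Hopf solution in $\lambda^n\Omega$ for the parameters $\nu$, $A_n\lambda^{-n}\delta$ and $\gamma$.

Fix $n_0$ so large that $\lambda^{n_0}\Omega\supset B_{\lambda^{j+2}}$, $A_{n_0}\lambda^{-n_0}\delta\le\lambda^{-2j}$, and the rescaled time interval is longer than $4M\kappa$. Put $t_{n_0}=0$. Let $\mathcal U$ be the set of $u_0$ for which $u_{n_0}(0)$ is prepared. This set is open in $V_p$.

The sequence $X$ with the single nonzero entry $a_0=2/M$ belongs to $\cK$, and $\Phi_j(X)$ is supported away from the origin. Its rescaling lies in $\mathcal U$, and so do sufficiently fine mollifications of it. Its norm in $L^2$ is at most a constant times $\kappa^{n_0}$. By increasing $n_0$ and shrinking $\mathcal U$, we can place $\mathcal U$ in any ball of $G$ about zero.

Let $u_0\in\mathcal U$. Repeated application of Lemma~\ref{l:step} gives times $t_n$ such that $u_n(0)$ is prepared, and
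\[
c\mu^{-n}\le t_{n+1}-t_n\le C\mu^{-n},\qquad
\|u(t)\|_{L^2(B_{2\lambda^{-n}})}\ge c\kappa^n\quad\text{for }t\in[t_n,t_{n+1}].
\]
The constants now depend on all the fixed parameters. In the units of $u_{n_0}$, the total time used is at most $2M\kappa/(1-\mu^{-1})<4M\kappa$. So the iteration never leaves $(0,T)$, and $t_n\uparrow T^*<T$.

On $[t_n,t_{n+1}]$, the quantity $T^*-t$ is comparable to $\mu^{-n}$. Since $\lambda=\mu^{(3-p)/2}$ and $\kappa^2=\mu^{-(11-5p)/2}$, this proves \eqref{conc}. The bounds \eqref{rates} follow from H\"older's inequality and \eqref{sob}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:thr}]
For $p\ge11/5$ this is the result of \cite{BKP} recalled in Section~\ref{s:pre}.

Let $p<11/5$, and translate so that $0\in\Omega$. Take $\nu$ and a smooth $u_0\in\mathcal U$ from Theorem~\ref{t:main}. Suppose that a weak solution belongs to $L^{\puniq}(0,T;V_p)$. By interpolation with its bounded $L^2$ norm, $\|u\|_{2p'}^2\le C\|\nabla u\|_p^{6/(5p-6)}$. Since $6p'/(5p-6)\le\puniq$, we get $u\otimes u\in L^{p'}((0,T)\times\Omega)$. Hence $u$ satisfies the energy equality and is a Leray--Hopf solution. But \eqref{rates} gives
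\[
\|\nabla u(t)\|_p^{\puniq}\ge c\,(T^*-t)^{-\frac{5p-9}{2p-3}},
\]
and the right side is not integrable, because $p\ge2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ns}]
Take $p=2$ in Theorem~\ref{t:main}. By \eqref{conc} and H\"older's inequality, $\|u(t)\|_q\ge c\,(T^*-t)^{-\frac12(1-3/q)}$. The right side does not belong to $L^s(0,T^*)$ when $2/s+3/q\le1$ and $q>3$.
\end{proof}

\end{document}
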